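\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=80pt]{geometry}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mF}{\mathbb{F}}
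\newcommand{\mS}{\mathbb{S}}
\newcommand{\SG}{\mathrm{S}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Spc}{\operatorname{Spc}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\fmod}{\operatorname{mod}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Nerves of steel and Schur finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Balmer's nerves of steel conjecture, which identifies the homological and triangular spectra of a rigid tensor triangulated category, was recently shown to fail in general. We prove it for every category whose objects are Schur finite, in a sense which makes no assumption on the characteristic. In particular, the conjecture holds for all commutative ring spectra, also equivariantly, and for all categories of moderate growth. One step of the proof uses monoidal splitting by a faithful object, which resembles a technique in the theory of abelian envelopes.
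\end{abstract}

\maketitle

\section*{Introduction}

By a `tt-category' we mean an essentially small triangulated category $\bK$ with a rigid symmetric monoidal structure which is exact in each variable. Balmer attached two spaces to $\bK$. The spectrum $\Spc\bK$ of \cite{B1} consists of the prime thick tensor ideals and governs the vanishing of objects. The homological spectrum $\Spc^h\bK$ of \cite{B3} consists of the maximal Serre tensor ideals in the abelianisation of $\bK$ and governs the nilpotence of morphisms. There is a canonical surjection
$$\phi:\Spc^h\bK\to\Spc\bK.$$
The statement that $\phi$ is a bijection, which originates in \cite{B3}, is known as the `nerves of steel conjecture'.

In \cite{B3} the conjecture was checked in the standard examples, using the nilpotence theorems available there. It holds for stratified categories by \cite{BHS}, and certain rational commutative ring spectra were treated in \cite{Hy}. In general it is false. Barthel, Hyslop and Ramzi obtained a counterexample from a free construction \cite{BHR}, and Coulembier gave another one \cite{C3}. This raises the problem of finding a general reason for its validity in the categories which occur in practice. To our knowledge it has remained open even for perfect modules over a commutative ring spectrum.

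We give such a reason. Call an object $X$ `Schur finite' if, for some $n\ge1$, the identity of $X^{\otimes n}$ is an $\End(\unit)$-linear combination of the endomorphisms given by the other elements of the symmetric group $\SG_n$. Over $\mQ$ this is equivalent to the usual condition from \cite{De,Ma}. Invertible objects are always Schur finite. We say that $\bK$ `has a model' if it is the homotopy category of a stable symmetric monoidal $\infty$-category with biexact tensor product.

\begin{thmA}\label{ThmA}
The map $\phi:\Spc^h\bK\to\Spc\bK$ is a bijection in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item Every object of $\bK$ is Schur finite.
\item The category $\bK$ has a model and is generated, as a thick subcategory closed under tensor products, by Schur finite objects.
\end{enumerate}
\end{thmA}

Theorem~\ref{Thm} gives a sharper version, one fibre of $\phi$ at a time. By \cite{BHR,C3} the finiteness hypothesis cannot be omitted.

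One step of our proof resembles Coulembier's construction of abelian envelopes \cite{C1}. There one passes to a category of sheaves in which a faithful and exact object splits the morphisms of interest, and then descends conclusions from the split case. A point of $\Spc^h\bK$ provides such a category of sheaves and such an object. Two distinct points split one triangle in two different ways: the first makes an object $Y$ look like $X\oplus\unit$, and the second makes $Y$ look like a summand of $X$. What descends is the vanishing of Schur functors, and this only depends on the image of the point in $\Spc\bK$. If the images agree, Schur functors therefore cannot tell $X$ from $X\oplus\unit$, which is impossible for Schur finite $X$.

The use of idempotents in $\mZ_{(p)}\SG_n$ to separate homology theories is due to J.~Smith, see \cite{HS} and \cite[Appendix~C]{Ra}. The link between symmetric group actions and growth is taken from the theory of tensor categories \cite{De,CEO,C2}.

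\subsection*{Application I: Ring spectra}
Theorem~\ref{ThmA} proves the conjecture for perfect modules over an arbitrary $\mathbb{E}_\infty$-ring, with no connectivity, rationality or noetherianity assumption. The same holds for commutative algebras in $G$-spectra, for any compact Lie group $G$, and for cellular motivic categories. In these cases the support theory for big objects of \cite{B4}, which satisfies the tensor product formula, can thus be regarded as taking values in $\Spc\bK$.

\subsection*{Application II: Moderate growth}
The conjecture holds for Karoubi tt-categories over a field in which the number of summands of $X^{\otimes n}$ grows at most exponentially, and for noetherian tt-categories with a generator. No model is needed for either statement. We also show that a family of homology theories with values in tensor categories of moderate growth detects nilpotence as soon as it detects all primes. Finally, the argument adapts to braided categories, such as the stable category of any braided finite tensor category. The conjecture was first considered beyond the symmetric setting in \cite{NVY}.

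\subsection*{Structure of the paper}
Section~\ref{Prel} fixes notation. Section~\ref{SecSplit} treats monoidal splitting at a homological prime, and Section~\ref{SecSchur} develops Schur finiteness in arbitrary characteristic. The two are combined in Section~\ref{SecMain}, which also contains the applications.

\section{Preliminaries}\label{Prel}

A {\bf tensor functor} is an additive symmetric monoidal functor. The dual of $X$ is written $X^\vee$. Throughout, $\bK$ is a tt-category.

\subsection{Triangular primes}

\subsubsection{}
A {\bf prime} of $\bK$ is a proper thick tensor ideal $\cP$ such that $X\otimes Y\in\cP$ implies $X\in\cP$ or $Y\in\cP$. We write $\bK_\cP$ for the Karoubi envelope of the Verdier quotient $\bK/\cP$. It is a non-zero tt-category. For every $V\in\bK_\cP$, the object $V\oplus V[1]$ is isomorphic to an object of $\bK/\cP$.

\subsubsection{}\label{Lambda}
For a prime number $\ell$, the identity of $\cone(\ell\cdot\id_\unit)$ is annihilated by $\ell^2$. Hence the tensor product of two such cones, for distinct prime numbers, is zero. So there is at most one prime number $p$ with $\cone(p\cdot\id_\unit)\notin\cP$. We set $\Lambda_\cP=\mZ_{(p)}$ if there is one and $\Lambda_\cP=\mQ$ otherwise. The category $\bK_\cP$ is $\Lambda_\cP$-linear.

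\subsubsection{}\label{Factor}
Let $F$ be a tensor functor out of $\bK$ which is either exact with values in a Karoubi tt-category, or homological with values in an abelian category. Suppose that the objects annihilated by $F$ form a prime $\cP$. Then $F$ factors through $\bK_\cP$. The induced functor annihilates no non-zero object. Indeed, $V[1]\simeq\unit[1]\otimes V$, so $F(V)=0$ implies $F(V\oplus V[1])=0$.

\subsection{Homological primes}\label{SecHom}

\subsubsection{}
We recall some material from \cite{BKS,B3}. The category $\fmod\bK$ of finitely presented additive functors from $\bK^{\mathrm{op}}$ to abelian groups is abelian. The Yoneda embedding $h:\bK\to\fmod\bK$ is homological, and every homological functor out of $\bK$ extends to an exact functor out of $\fmod\bK$. Each object of $\fmod\bK$ is the image of $h(a)$ for some morphism $a$ in $\bK$. Day convolution gives $\fmod\bK$ a right exact tensor product for which $h$ is a tensor functor. Since $hX$ is rigid, $hX\otimes-$ is exact.

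\subsubsection{}
A {\bf Serre ideal} is a Serre subcategory stable under tensoring with arbitrary objects. A {\bf homological prime} is a maximal proper Serre ideal $\cB\subset\fmod\bK$. The quotient $\bA_\cB=(\fmod\bK)/\cB$ inherits a right exact tensor product, and has no Serre ideals other than $0$ and itself. We obtain a homological tensor functor
$$h_\cB:\bK\to\bA_\cB.$$
The objects annihilated by $h_\cB$ form a prime $\phi(\cB)$. The following is proved in \cite{B3}.

\begin{theorem}[Balmer]\label{ThmBal}
\begin{enumerate}[label=(\roman*)]
\item The map $\phi$ is surjective.
\item If a morphism $f$ in $\bK$ satisfies $h_\cB(f)=0$ for all homological primes $\cB$, then $f^{\otimes n}=0$ for some $n$.
\end{enumerate}
\end{theorem}

We will also need the argument behind part (i), so we recall it.

\begin{lemma}\label{LemMax}
Let $\cS\subset\fmod\bK$ be a Serre ideal for which $\cP=h^{-1}(\cS)$ is prime. Then $\cS$ is contained in a homological prime $\cB$ with $\phi(\cB)=\cP$.
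\end{lemma}
\begin{proof}
Choose $\cB\supset\cS$ maximal among the Serre ideals which contain no $hX$ with $X\notin\cP$. The objects $N$ with $hX\otimes N\in\cB$ for some $X\notin\cP$ form a Serre ideal with the same property, so they all lie in $\cB$. This applies to the cokernel of $h(\ev_X)$ for $X\notin\cP$, because $X\otimes\ev_X$ is a split epimorphism. A Serre ideal strictly larger than $\cB$ contains $hX$ for some $X\notin\cP$. It then contains both the image and the cokernel of $h(\ev_X)$, and hence $\unit$.
\end{proof}

\section{Monoidal splitting at a homological prime}\label{SecSplit}

\subsection{A faithful splitting object}

\subsubsection{}
Fix a homological prime $\cB$ and abbreviate $\bA=\bA_\cB$ and $\bar X=h_\cB(X)$. The ind-completion $\Ind\bA$ is a Grothendieck category, generated by the objects $\bar X$, with a cocontinuous tensor product. It is a localisation of the category of presheaves on $\bK$, and takes the place of the category of sheaves in \cite{C1}. Choose a monomorphism $\unit\to E$ into an injective object of $\Ind\bA$.

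The next proposition is the counterpart of \cite[Proposition~3.3.3]{C1}. The flatness of $E$ goes back to \cite{BKS}.

\begin{prop}\label{PropE}
\begin{enumerate}[label=(\roman*)]
\item For every $n$, the functor $E^{\otimes n}\otimes-:\bA\to\Ind\bA$ is exact and faithful.
\item For $X,Y\in\bK$ and a monomorphism $i:\bar X\to\bar Y$, the morphism $E\otimes i$ is a split monomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
Take a distinguished triangle $X\to Y\to Z\to X[1]$ and $W\in\bK$. The sequence
$$h(W\otimes Z^\vee)\to h(W\otimes Y^\vee)\to h(W\otimes X^\vee)$$
is exact, since its value on $V\in\bK$ is obtained by applying $\bK(V\otimes-,W)$ to the triangle. Pass to $\bA$ and apply the exact functor $\Hom(-,E)$. By adjunction, we find that
$$E\otimes\bar X\to E\otimes\bar Y\to E\otimes\bar Z$$
becomes exact under each $\Hom(\bar W,-)$. As the $\bar W$ are generators, this sequence is exact.

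The right exact functor $\fmod\bK\to\Ind\bA$ given by tensoring with $E$ thus restricts to a homological functor on $\bK$, so it is exact. Hence $E\otimes-$ is exact on $\bA$ and, by passing to filtered colimits, on $\Ind\bA$. It follows that $E^{\otimes n}\otimes-$ is exact and that $\unit$ embeds in $E^{\otimes n}$. The objects of $\bA$ annihilated by $E^{\otimes n}\otimes-$ therefore form a proper Serre ideal, which must be zero. This proves (i).

By adjunction $E\otimes\bar X$ is injective, and by (i) the morphism $E\otimes i$ is a monomorphism. This proves (ii).
\end{proof}

The next statement is familiar in tensor categories. The tensor product of $\bA$ is only right exact, and we obtain the statement by descent from the split case.

\begin{corollary}\label{CorFil}
Let $0\to\bar X\to\bar Y\to\bar Z\to0$ be exact in $\bA$, with $X,Y,Z\in\bK$. Then $\bar Y^{\otimes n}$ has a finite $\SG_n$-stable filtration whose associated graded object is equivariantly isomorphic to $(\bar X\oplus\bar Z)^{\otimes n}$.
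\end{corollary}
\begin{proof}
For $T\subset\{1,\dots,n\}$, let $Y_T$ be the tensor product with $\bar X$ in the positions in $T$ and $\bar Y$ elsewhere. Let $F^j\subset\bar Y^{\otimes n}$ be the sum of the images of the $Y_T$ with $|T|=j$. By right exactness, the cokernel of $\bigoplus_{i\notin T}Y_{T\cup\{i\}}\to Y_T$ is the tensor product with $\bar X$ in the positions in $T$ and $\bar Z$ elsewhere. So we have an equivariant epimorphism
\begin{equation}\label{eqgr}
(\bar X\oplus\bar Z)^{\otimes n}\to\bigoplus_{j=0}^nF^j/F^{j+1}.
\end{equation}
The same construction applies to any short exact sequence in $\Ind\bA$, and gives an isomorphism when the sequence is split. Since $E^{\otimes n}\otimes-$ is exact, it turns \eqref{eqgr} into the corresponding morphism for
$$0\to E\otimes\bar X\to E\otimes\bar Y\to E\otimes\bar Z\to0,$$
which is split by Proposition~\ref{PropE}(ii). By Proposition~\ref{PropE}(i), the morphism \eqref{eqgr} is an isomorphism.
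\end{proof}

\subsection{Separating two homological primes}

The following nilpotence argument is standard, see \cite{BKS,B3}.

\begin{lemma}\label{LemNil}
If $g:Y\to\unit$ in $\bA_\cB$ is not an epimorphism, then $g^{\otimes n}=0$ for some $n$.
\end{lemma}
\begin{proof}
Consider the objects $N$ for which $g^{\otimes n}\otimes N:Y^{\otimes n}\otimes N\to N$ vanishes for some $n$. They are closed under subobjects, quotients and tensor products with arbitrary objects. If the exponent $m$ works for $N'\subset N$ and $n$ works for $N/N'$, then $g^{\otimes n}\otimes N$ factors through $N'$, so $m+n$ works for $N$. These objects thus form a Serre ideal. It contains the non-zero cokernel of $g$, so it contains $\unit$.
\end{proof}

\begin{prop}\label{PropSep}
For distinct homological primes $\cB$ and $\cB'$, there is a distinguished triangle $X\to Y\to\unit\to X[1]$ in $\bK$ such that
\begin{enumerate}[label=(\roman*)]
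\item the sequence $0\to h_\cB(X)\to h_\cB(Y)\to\unit\to0$ is exact;
\item the morphism $h_{\cB'}(X)\to h_{\cB'}(Y)$ is an epimorphism.
\end{enumerate}
\end{prop}
\begin{proof}
By maximality, some object of $\cB$ is not in $\cB'$. Write it as the image of $h(a)$ for $a:U\to V$, and let $f:\unit\to V\otimes U^\vee$ correspond to $a$ by adjunction. Then $h_\cB(f)=0$ and $h_{\cB'}(f)\neq0$. The fibre $g_0:Y_0\to\unit$ of $f$ therefore becomes an epimorphism under $h_\cB$, but not under $h_{\cB'}$. By Lemma~\ref{LemNil}, some tensor power $g:Y\to\unit$ of $g_0$ satisfies $h_{\cB'}(g)=0$. By right exactness, $h_\cB(g)$ is still an epimorphism.

Complete $g$ to a triangle as in the statement. Then (ii) is immediate. The functor $h_\cB$ annihilates $\unit\to X[1]$, hence also its tensor product with $\unit[-1]$, and (i) follows.
\end{proof}

\section{Schur finiteness}\label{SecSchur}

Let $\Lambda$ be $\mQ$ or $\mZ_{(p)}$, with residue field $\mF$. Let $\bD$ be a non-zero $\Lambda$-linear additive Karoubi symmetric monoidal category.

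\subsection{Schur functors}

\subsubsection{}
Let $H$ be a finite product of symmetric groups. Both $\mQ$ and $\mF$ are splitting fields for $H$. If $\Lambda=\mZ_{(p)}$, then idempotents lift from $\mF H$ to $\Lambda H$. Indeed, they lift to $\mZ_pH$, and the idempotents of $\mQ H$ are dense among those of $\mQ_pH$, since $\mQ H$ is a product of matrix algebras over $\mQ$. So $\Lambda H$ is semiperfect.

For each simple $\mF H$-module $D$ we choose a primitive idempotent $e_D\in\Lambda H$ with $e_DD\neq0$. Suppose that $H$ acts on $V\in\bD$ and that $e$ is an idempotent $r\times r$ matrix over $\Lambda H$. Decomposing the projective module $e(\Lambda H)^r$ into indecomposables gives
\begin{equation}\label{eqe}
eV^{\oplus r}\simeq\bigoplus_D(e_DV)^{\oplus\dim eD^{\oplus r}}.
\end{equation}

\subsubsection{}
For a simple $\mF\SG_n$-module $D$ and $X\in\bD$ we set $\mS_DX=e_DX^{\otimes n}$. This construction commutes with tensor functors. From \eqref{eqe} we obtain
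\begin{align}
X^{\otimes n}&\simeq\bigoplus_D(\mS_DX)^{\oplus\dim D},\label{eqpow}\\
\mS_D(X\oplus Y)&\simeq\bigoplus_{D',D''}(\mS_{D'}X\otimes\mS_{D''}Y)^{\oplus[\ind(D'\boxtimes D''):D]},\label{eqsum}\\
\mS_D(X\otimes Y)&\simeq\bigoplus_{D',D''}(\mS_{D'}X\otimes\mS_{D''}Y)^{\oplus[D'\otimes D'':D]}.\label{eqprod}
\end{align}
The brackets denote composition multiplicities. In \eqref{eqsum}, $D'$ and $D''$ run over the simple modules of $\SG_a$ and $\SG_b$ with $a+b=n$, and we induce to $\SG_n$. In \eqref{eqprod}, they run over the simple modules of $\SG_n$.

\begin{lemma}\label{LemBig}
There is no constant $C$ such that $\dim D\le C^n$ for all $n$ and all simple $\mF\SG_n$-modules $D$.
\end{lemma}
\begin{proof}
Set $q=p$ if $\mF=\mF_p$ and $q=2$ if $\mF=\mQ$. Consider the partition with parts $(q-1)m,\,(q-1)(m-1),\dots,\,q-1$, of size $n=(q-1)m(m+1)/2$. Its hook lengths have the form $qa+b$ with $0\le a<m$ and $0<b<q$. If $\mF=\mF_p$, the Specht module thus has defect zero. So in either case it is simple over $\mF$. By the hook length formula, its dimension is at least
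$$\frac{n!}{(qm)^n}\ge\Big(\frac{n}{3qm}\Big)^n\ge\Big(\frac{m+1}{12}\Big)^n.\qedhere$$
\end{proof}

\subsection{Schur finite objects}

The definition of Schur finiteness in the introduction makes sense in any additive symmetric monoidal category, and the property is preserved by tensor functors. The counting argument in the next proof is that of Latyshev \cite{La}. For tensor categories, compare \cite[\S4]{CEO}.

\begin{prop}\label{PropSF}
For $X\in\bD$, the following conditions are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $X$ is Schur finite.
\item There is a constant $C$ such that $\dim D\le C^m$ for all $m$ and all simple $\mF\SG_m$-modules $D$ with $\mS_DX\neq0$.
\item We have $\mS_DX=0$ for some $D$.
\end{enumerate}
\end{prop}
\begin{proof}
Lemma~\ref{LemBig} shows that (ii) implies (iii). If (iii) holds, then $e_D$ acts as zero. Some permutation has an invertible coefficient in $e_D$, and multiplying by its inverse gives (i).

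Assume (i), with a relation on $X^{\otimes n}$. Set $R=\End(\unit)$ and let $A$ be the image of $R\SG_m$ in $\End(X^{\otimes m})$. Suppose that $\sigma\in\SG_m$ is decreasing on a set $T$ of $n$ positions. Applying the relation to the tensor factors in $T$ expresses $\sigma$, in $A$, as a linear combination of the $\sigma\tau$ with $\tau\neq1$ a permutation of $T$. These are lexicographically smaller than $\sigma$. So $A$ is spanned by the permutations without a decreasing subsequence of length $n$. Such a permutation is a union of $n-1$ increasing subsequences, and is determined by the resulting colourings of positions and values. Hence $A$ is spanned over $R$ by at most $(n-1)^{2m}$ elements.

If $\mS_DX\neq0$, then $Ae_D$ is a non-zero finitely generated $R$-module and a summand of $A$. So $e_D$ is non-zero in $A\otimes_R\kappa$, for some algebraically closed field $\kappa$ over $R$. It then acts non-trivially on a simple module $L$ of that algebra. By \eqref{eqe} we have $\dim D\le\dim_\kappa L\le(n-1)^m$, which proves (ii).
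\end{proof}

\begin{definition}
For $X,Y\in\bD$, we write $X\preceq Y$ if $\mS_DY=0$ implies $\mS_DX=0$, for all $n$ and all simple $\mF\SG_n$-modules $D$.
\end{definition}

\begin{lemma}\label{LemAbs}
If $X\oplus\unit\preceq X$, then $X$ is not Schur finite.
\end{lemma}
\begin{proof}
We have $\mS_D\unit=\unit$ if $D$ is trivial and $\mS_D\unit=0$ otherwise. By \eqref{eqsum}, $\mS_D(V\oplus\unit)$ is thus a sum of objects $\mS_{D'}V$, with multiplicities independent of $V$. Hence $V\preceq W$ implies $V\oplus\unit\preceq W\oplus\unit$. By induction,
$$\unit^{\oplus n}\preceq X\oplus\unit^{\oplus n}\preceq X\qquad\text{for all }n.$$
The regular representation of $\SG_n$ is a summand of $(\Lambda^n)^{\otimes n}$. So $\mS_D(\unit^{\oplus n})\neq0$, and therefore $\mS_DX\neq0$, for every simple $\mF\SG_n$-module $D$.
\end{proof}

\subsection{Schur finiteness at a prime}

\begin{definition}
An object of $\bK$ is {\bf Schur finite at $\cP$} if its image in $\bK_\cP$ is Schur finite. We call $\bK$ {\bf locally Schur finite} if every object is Schur finite at every prime.
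\end{definition}

\begin{lemma}\label{LemFun}
For $F$ and $\cP$ as in \ref{Factor}, an object $X$ is Schur finite at $\cP$ if and only if $F(X)$ is Schur finite. In particular, for an exact tensor functor $F:\bK\to\bL$ and a prime $\cQ$ of $\bL$, the object $X$ is Schur finite at $F^{-1}(\cQ)$ if and only if $F(X)$ is Schur finite at $\cQ$.
\end{lemma}
\begin{proof}
The induced functor out of $\bK_\cP$ commutes with the $\mS_D$, formed over $\Lambda_\cP$, and detects zero objects. Now use Proposition~\ref{PropSF}(iii). For the second claim, compose $F$ with $\bL\to\bL_\cQ$.
\end{proof}

Over $\mQ$, the argument for triangles below goes back to \cite{Gu,Ma}.

\begin{prop}\label{PropThick}
If $\bK$ has a model, then the objects which are Schur finite at $\cP$ form a thick subcategory. It is closed under tensor products and contains the invertible objects.
\end{prop}
\begin{proof}
Condition \ref{PropSF}(ii) passes to summands. It passes to direct sums and tensor products by \eqref{eqsum} and \eqref{eqprod}, as the index of $\SG_a\times\SG_b$ in $\SG_{a+b}$ is at most $2^{a+b}$. If $L$ is invertible, the braiding on $L\otimes L$ is a unit in $\End(L\otimes L)=\End(\unit)$, so $L$ is Schur finite. In particular our objects are closed under shifts.

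Let $X\to Y\to Z$ be a cofibre sequence in the model, with $X$ and $Z$ Schur finite at $\cP$. Choose a simple $\mF\SG_n$-module $D$ with $\mS_D(X\oplus Z)=0$ in $\bK_\cP$. The $n$-th tensor power of the arrow $X\to Y$ is a cube, indexed by the subsets $T\subset\{1,\dots,n\}$, with $Y$ in the positions in $T$. Let $F_j$ be its colimit over the subsets with $|T|\le j$. This gives an $\SG_n$-equivariant tower
$$0=F_{-1}\to F_0\to\cdots\to F_n=Y^{\otimes n}.$$
The cofibre $G_j$ of $F_{j-1}\to F_j$ is the part of $(X\oplus Z)^{\otimes n}$ with $j$ factors $Z$. In $\bK_\cP$ we therefore have $e_DG_j=0$. The sequence $e_DF_{j-1}\to e_DF_j\to e_DG_j$ is a summand of $F_{j-1}\to F_j\to G_j$, so it is exact under every $\Hom(W,-)$. By induction $e_DF_j=0$ for all $j$, and hence $\mS_DY=0$.
\end{proof}

\section{Main theorem and applications}\label{SecMain}

\subsection{Main results}

\begin{theorem}\label{Thm}
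Let $\cP$ be a prime of a tt-category $\bK$. If every object of $\bK$ is Schur finite at $\cP$, then there is exactly one homological prime $\cB$ with $\phi(\cB)=\cP$. In particular, $\phi$ is a bijection when $\bK$ is locally Schur finite.
\end{theorem}
\begin{proof}
Existence is Theorem~\ref{ThmBal}(i). Suppose that $\phi(\cB)=\phi(\cB')=\cP$ with $\cB\neq\cB'$, and take $X$ and $Y$ as in Proposition~\ref{PropSep}. We form Schur functors over $\Lambda_\cP$. By \ref{Factor}, the relation $\preceq$ in $\bK_\cP$ can be tested in either of $\bA_\cB$ and $\bA_{\cB'}$.

By \ref{PropSep}(i) and Corollary~\ref{CorFil}, an idempotent which annihilates $h_\cB(Y)^{\otimes n}$ also annihilates $h_\cB(X\oplus\unit)^{\otimes n}$. So $X\oplus\unit\preceq Y$. By \ref{PropSep}(ii), the object $h_{\cB'}(Y)^{\otimes n}$ is an equivariant quotient of $h_{\cB'}(X)^{\otimes n}$. So $Y\preceq X$. Together these give $X\oplus\unit\preceq X$ in $\bK_\cP$. By Lemma~\ref{LemAbs}, $X$ is not Schur finite at $\cP$, a contradiction.
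\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
A Schur finite object is Schur finite at every prime. So $\bK$ is locally Schur finite in case (i), and by Proposition~\ref{PropThick} also in case (ii).
\end{proof}

\begin{remark}
Local Schur finiteness is not necessary for $\phi$ to be a bijection. For $t\notin\mZ$, Deligne's category $\underline{\mathrm{Rep}}(\mathrm{GL}_t)$ over $\mathbb{C}$ is semisimple, and both spectra of its bounded derived category consist of one point. However, no Schur functor annihilates its generator.
\end{remark}

\subsection{Ring spectra}

\begin{theorem}\label{ThmRing}
The following tt-categories are locally Schur finite, and hence satisfy the nerves of steel conjecture:
\begin{enumerate}[label=(\roman*)]
\item the category of perfect modules over any $\mathbb{E}_\infty$-ring;
\item the category of compact modules over any commutative algebra $R$ in the $\infty$-category of genuine $G$-spectra, for a compact Lie group $G$.
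\end{enumerate}
\end{theorem}
\begin{proof}
The category in (i) is generated by its unit, so Proposition~\ref{PropThick} applies.

By \cite{BGH}, which extends \cite{BS}, every prime of the category of compact $G$-spectra is the preimage of a prime of finite spectra under a geometric fixed point functor. By (i) and Lemma~\ref{LemFun}, the category of compact $G$-spectra is thus locally Schur finite. Applying Lemma~\ref{LemFun} to $R\otimes-$ shows that the modules $R\otimes G/H_+$ are Schur finite at every prime. They generate the compact $R$-modules as a thick subcategory, so (ii) follows from Proposition~\ref{PropThick}.
\end{proof}

\begin{example}
Theorem~\ref{ThmA}(ii) applies whenever $\bK$ has a model and is generated by invertible objects, for instance to compact cellular modules over a motivic $\mathbb{E}_\infty$-ring. It also applies to the thick tensor subcategory of rational geometric motives over a perfect field generated by smooth projective curves and their duals, since these are Schur finite by \cite{Ki}.
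\end{example}

\subsection{Moderate growth}

\begin{corollary}\label{CorMod}
Let $\bK$ be Karoubi and linear over a field. Suppose that for each $X$ there is a constant $C$ such that $X^{\otimes n}$ is never a direct sum of more than $C^n$ non-zero objects, for $n\ge1$. Then $\phi$ is a bijection.
\end{corollary}
\begin{proof}
By \eqref{eqpow}, every object satisfies \ref{PropSF}(ii).
\end{proof}

\begin{example}
By a {\bf tensor category of moderate growth} we mean a rigid abelian symmetric monoidal category in which $\End(\unit)$ is a field and the length of $X^{\otimes n}$ is bounded by an exponential in $n$, for each $X$. Corollary~\ref{CorMod} applies to its bounded derived category, and to the bounded homotopy category of any full Karoubi rigid monoidal additive subcategory. An example of the latter is the category of tilting modules of a reductive group, in any characteristic.
\end{example}

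\begin{prop}\label{PropNoeth}
Suppose that $R=\bigoplus_i\bK(\unit,\unit[i])$ is a graded-commutative noetherian ring, that all graded morphism spaces $\Hom^\ast(X,Y)$ are finitely generated over $R$, and that $\bK$ is generated as a thick subcategory by one object $G$. Then $\bK$ is locally Schur finite, so $\phi$ is a bijection.
\end{prop}
\begin{proof}
Fix a prime $\cP$. By \cite{B2}, the homogeneous $r\in R$ with $\cone(r)\notin\cP$ are the homogeneous elements of a prime ideal $\fp$, and localising the morphism spaces at $\fp$ gives a tt-category. Let $\bL$ be its Karoubi envelope. It is $\Lambda_\cP$-linear and $\bK\to\bK_\cP$ factors through it.

Let $Q$ be the tensor product of the cones of finitely many homogeneous generators of $\fp$. Then $Q\notin\cP$. For $V\in\bL$, the graded $R_\fp$-module $\Hom^\ast_\bL(G,Q\otimes V)$ is finitely generated and annihilated by a power of $\fp$, so it has finite length $\lambda(V)$. If $\lambda(V)=0$, then $Q\otimes V=0$, so $V$ vanishes in $\bK_\cP$.

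For $X\in\bK$, the object $X^\vee\otimes G$ is a summand of an iterated extension of finitely many shifts of $G$, say $c$. By adjunction $\lambda(X\otimes V)\le c\,\lambda(V)$, so $\lambda(X^{\otimes n})\le c^n\lambda(\unit)$. By \eqref{eqpow}, we find $\dim D\le c^n\lambda(\unit)$ whenever $\mS_DX\neq0$ in $\bK_\cP$.
\end{proof}

\subsection{Nilpotence theorems}

Classifications of primes are usually deduced from nilpotence theorems, as in \cite{HS}. The following converse holds for an arbitrary tt-category $\bK$.

\begin{theorem}
Consider homological tensor functors $H_i:\bK\to\bT_i$ to tensor categories of moderate growth. Suppose that every prime of $\bK$ is of the form $\{X\mid H_i(X)=0\}$ for some $i$. If a morphism $f$ satisfies $H_i(f)=0$ for all $i$, then $f^{\otimes n}=0$ for some $n$.
\end{theorem}
\begin{proof}
By \eqref{eqpow} and Proposition~\ref{PropSF}, all objects of $\bT_i$ are Schur finite. So $\bK$ is locally Schur finite, by Lemma~\ref{LemFun}. Take a homological prime $\cB$, and choose $i$ such that $H_i$ annihilates precisely the objects of $\phi(\cB)$. The kernel of the exact tensor functor $\fmod\bK\to\bT_i$ extending $H_i$ is a Serre ideal, which contains the image of $h(f)$. By Lemma~\ref{LemMax} it lies in a homological prime over $\phi(\cB)$, and by Theorem~\ref{Thm} this must be $\cB$. Hence $h_\cB(f)=0$ for all $\cB$, and Theorem~\ref{ThmBal}(ii) applies.
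\end{proof}

\subsection{Braided categories}

\subsubsection{}
We now allow $\bK$ to be braided rather than symmetric. The constructions of $\bA_\cB$, $h_\cB$ and $\phi$ do not use the symmetry. Neither does Section~\ref{SecSplit}, provided that $\SG_n$ is replaced by the braid group $\Br_n$ in Corollary~\ref{CorFil}. Let $k$ be an algebraically closed field.

\begin{theorem}\label{ThmBr}
Let $\bK$ be a Karoubi $k$-linear rigid braided monoidal triangulated category with finite dimensional morphism spaces, which satisfies the growth condition of Corollary~\ref{CorMod}. Then $\phi$ is injective.
\end{theorem}
\begin{proof}
Suppose that $\phi(\cB)=\phi(\cB')=\cP$ with $\cB\neq\cB'$. For $V\in\bK$, let $A_n(V)$ be the image of $k\Br_n$ in $\End(h_\cB(V)^{\otimes n})$. It is a quotient of the finite dimensional image of $k\Br_n$ in $\End(V^{\otimes n})$. A simple module of the latter algebra factors through $A_n(V)$ if and only if the corresponding primitive idempotent $e$ satisfies $eV^{\otimes n}\notin\cP$. Let $I_n(V)$ be the set of isomorphism classes of simple $k\Br_n$-modules which factor through $A_n(V)$. It depends only on $\cP$, so it can also be computed with $\cB'$. We now write $V\preceq W$ if $I_n(V)\subset I_n(W)$ for all $n$.

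Take $X$ and $Y$ as in Proposition~\ref{PropSep}. By Corollary~\ref{CorFil}, $A_n(X\oplus\unit)$ is a quotient of $A_n(Y)$. Computing with $\cB'$ and using \ref{PropSep}(ii) gives $Y\preceq X$. Hence $X\oplus\unit\preceq X$.

The braid group acts on $(V\oplus\unit)^{\otimes n}=\bigoplus_a(V^{\otimes a})^{\oplus\binom na}$ through homomorphisms
$$k\Br_n\to\mathrm{Mat}_{\binom na}(k\Br_a),\qquad 0\le a\le n,$$
given by deleting strands, which do not depend on $V$. So $A_n(V\oplus\unit)$ is a subalgebra of $\prod_a\mathrm{Mat}_{\binom na}(A_a(V))$. Consequently $I_n(V\oplus\unit)$ consists of the composition factors of the $k\Br_n$-modules $D^{\oplus\binom na}$ with $D\in I_a(V)$ and $0\le a\le n$. In particular, $V\preceq W$ implies $V\oplus\unit\preceq W\oplus\unit$.

As in Lemma~\ref{LemAbs} we obtain $\unit^{\oplus n}\preceq X$ for all $n$, so $I_n(X)$ contains every simple $k\SG_n$-module $D$. Then $X^{\otimes n}$ is a sum of at least $\dim D$ non-zero objects, for each such $D$. By Lemma~\ref{LemBig} this contradicts the growth condition.
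\end{proof}

\begin{example}
Theorem~\ref{ThmBr} applies to the stable category of every braided finite tensor category over $k$, because the length of $X^{\otimes n}$ is at most $\mathrm{FPdim}(X)^n$. No assumption on the characteristic or on finite generation of cohomology is required.
\end{example}

\end{document}
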